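\documentclass{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\def\BZ{\mathbb Z}
\def\BC{\mathbb C}
\def\BE{\mathbb E}
\def\BP{\mathbb P}
\def\cB{\mathcal B}
\def\cM{\mathcal M}
\def\cL{\mathcal L}
\def\cH{\mathcal H}
\def\e{\epsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}
\def\Ad{\operatorname{Ad}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{The Eguchi--Kawai reduction and its threshold in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Eguchi--Kawai reduction asserts that, as $N\to\infty$, the Wilson loops of $U(N)$ lattice Yang--Mills theory on $\BZ^d$ can be computed from a model of only $d$ unitary matrices. It is true order by order in the inverse coupling $\beta$, and it is expected to fail when the center symmetry of the matrix model breaks. We locate this point as $d\to\infty$. The reduction holds, with an arbitrary twist, for $|\beta|\le(1-o(1))/d$. The constant $1$ is optimal: beyond it the center symmetry of the untwisted model breaks, and the two models have different plaquettes.
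\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Eguchi--Kawai reduction}

In 1982 Eguchi and Kawai proposed that large $N$ lattice gauge theory does not depend on the size of the lattice, even if the lattice has a single site \cite{EK}. Our purpose is to find the range of strong couplings in which this is true.

Fix $d\ge2$, let the gauge group be $U(N)$ or $SU(N)$, and write
$$\tr=\frac1N\Tr,\qquad \beta=\frac{b}{d-1}.$$
We compare two probability measures, each with density proportional to $e^S$ with respect to Haar measure.
\begin{itemize}
\item The \emph{lattice model} has one matrix for each edge of a box in $\BZ^d$, and
$$S=N\beta\sum_p\Re\Tr U_p ,$$
summed over unoriented plaquettes. The boxes exhaust $\BZ^d$ as $N\to\infty$, and the boundary conditions are arbitrary.
\item The \emph{reduced model} has matrices $U_1,\dots,U_d$, and
$$S=N\beta\sum_{\mu<\nu}\Re\big(z_{\mu\nu}\Tr U_\mu U_\nu U_\mu^{-1}U_\nu^{-1}\big).$$
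The \emph{twist} $z_{\mu\nu}=\bar z_{\nu\mu}$ consists of numbers of modulus one, which may depend on $N$. The original model has $z=1$. The twisted one is due to Gonz\'alez-Arroyo and Okawa \cite{GO}.
\end{itemize}
A lattice path $\ell$ has a holonomy $U_\ell$. Remembering only the directions of its steps gives a word $U_{\bar\ell}$ in the reduced model. For a closed path put
$$z(\ell)=\prod_{\mu<\nu}z_{\mu\nu}^{\oint_\ell x_\mu\,dx_\nu},$$
and let $W_\ell(b)\in\BC[[b]]$ be its planar strong coupling series on $\BZ^d$, defined in Section \ref{sub.formal}.

\begin{theorem}\label{thm.main}
For every $B<1$ there is $d_0$ such that the following hold for $d\ge d_0$, real $|b|\le B$ and every twist. For a closed path $\ell$ the series $W_\ell(b)$ converges, and
\begin{equation}\label{eq.EK}
\lim_{N\to\infty}z(\ell)\tr U_{\bar\ell}\;=\;W_\ell(b)\;=\;\lim_{N\to\infty}\tr U_\ell .
\end{equation}
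For an open path, $\tr U_{\bar\ell}\to0$. All limits are in probability, each in its own model. If $B$ is smaller than an absolute constant, one can take $d_0=2$.
\end{theorem}

The vanishing of open paths says that the \emph{center symmetry} $U_\mu\mapsto e^{i\theta_\mu}U_\mu$ is unbroken. Eguchi and Kawai assumed this property. It is automatic for formal power series, so their argument proves the following statement about the series $W^{\mathrm{red}}$ of the reduced model.

\begin{theorem}[\cite{EK,GO}]\label{thm.formal}
In $\BC[[b]]$ we have $z(\ell)W^{\mathrm{red}}_{\bar\ell}=W_\ell$ for closed paths, and $W^{\mathrm{red}}_{\bar\ell}=0$ for open paths.
\end{theorem}

\subsection{The threshold}

Theorem \ref{thm.formal} gives no indication of where the reduction stops being true. The next result shows that Theorem \ref{thm.main} reaches that point.

\begin{theorem}\label{thm.fail}
Let $1<b<2$ and $z=1$, and let $d$ be sufficiently large in terms of $b$. Then the second equality in \eqref{eq.EK} still holds, but the first does not. Indeed, for a plaquette $p$,
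$$\liminf_{N\to\infty}\BE\Re\tr U_{\bar p}\;\ge\;\frac{7(b-1)^2}{16b^2}\;>\;|W_p(b)| .$$
Moreover the center symmetry is broken: there is no subsequence along which $\tr U_{\bar\ell}\to0$ in probability for all open paths.
\end{theorem}

Thus the first positive coupling at which the Eguchi--Kawai reduction fails is
$$\beta_c(d)=\frac{1+o(1)}{d}.$$
We do not estimate $d_0$. In a given dimension, such as $d=4$, we obtain the reduction only for $|b|$ below an absolute constant.

\subsection{Some physics, and earlier work}

Bhanot, Heller and Neuberger found, by perturbation theory and simulation, that the center symmetry breaks at weak coupling \cite{BHN}; see also \cite{KM,Ok}. Symmetry breaking in the twisted model was observed in \cite{TV}. A modern account of the reduction is \cite{KUY}.

The value $b=1$ is what a standard mean field calculation predicts. If the links are independent and have trace $m$, the entropy cost per link is $m^2$. The plaquette is $m^4$ on the lattice, but $2m^2-m^4$ in the reduced model. The gain in free energy per link of the latter is therefore $(b-1)m^2-bm^4/2$. This calculation gives a lower bound for the free energy, which we use for Theorem \ref{thm.fail}. It does not exclude other phases for $b<1$, and it cannot give an exact identity such as \eqref{eq.EK} in a fixed dimension.

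On the rigorous side, Collins, Guionnet and Maurel-Segala proved convergence of unitary multi-matrix models at small coupling \cite{CGM}. Chatterjee did so for $SO(N)$ lattice gauge theory \cite{Ch}; for the unitary groups see \cite{Ja,BCS}, and for the heat kernel action see \cite{Le}. The reduction can be pieced together from these results when $\beta$ is below a small constant depending on $d$. Shen, Zhu and Zhu used Langevin dynamics and the Bakry--\'Emery criterion to prove factorization on the lattice for $SU(N)$ and $|b|<1/16$ \cite{SZZ}; see \cite{Ni} for $U(N)$, and \cite{CNS} for the area law when $b<1/8$. We know of no earlier proof that reaches the transition of the reduced model for $d\ge3$.

\subsection{The main ideas}

Take any large $N$ limit of either model, and use it as the initial condition of a free Langevin dynamics with a \emph{complex} coupling $a$. As time tends to infinity, each Taylor coefficient in $a$ of each Wilson loop converges to that of the planar series. If the loops stay bounded on a disc, Vitali's theorem turns this into convergence of functions. At $a=b$ the dynamics is stationary, so the limit we started from is the sum of the planar series.

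The advantage is that a bound can tolerate errors. We prove it by a mean field approximation with error $O(d^{-1/2})$, and still reach an exact conclusion. For the reduced model we must also know that the initial condition is close to the disordered state. This comes from an entropy inequality whose constant is the sharp one.

Several ingredients are borrowed. We use Vitali's theorem in the form in which Garoufalidis and L\^e apply it to the colored Jones polynomial \cite{GL}. Langevin dynamics was applied to reduced models by Alfaro and Sakita \cite{AS}, and its free version rests on \cite{Bi,BS}. Our way of keeping the links nearly unitary is a variant of gauge cooling \cite{SSS}. The mean field approximation is a free analogue of propagation of chaos \cite{Sz}.

\section{Three forms of the loop equations}

\subsection{The formal equations}\label{sub.formal}

We treat the two models together. A \emph{link} $e$ is a positively oriented edge of $\BZ^d$, or an index $\mu$. Each link has $2(d-1)$ \emph{staples}. On the lattice they are the holonomies of the three-step paths that join the ends of $e$ around a plaquette. In the reduced model they are
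$$z_{\nu\mu}U_\nu U_\mu U_\nu^{-1},\qquad z_{\mu\nu}U_\nu^{-1}U_\mu U_\nu\qquad(\nu\ne\mu).$$
Let $\Sigma_e$ be the average of the staples, let $\Sigma_e^\sharp$ be the average of their inverses, and put
$$K_e=\Sigma_eU_e^{-1}-U_e\Sigma_e^\sharp .$$
For unitary links, $\Sigma_e^\sharp=\Sigma_e^*$ and $K_e^*=-K_e$. In the reduced model every trace vanishes on $K_\mu$, by cyclicity.

A \emph{word} is a monomial in the letters $U_e^{\pm1}$, with no cancellations performed. Let $w$ be a function on words that is invariant under cyclic rotation and equals $1$ on the empty word. Extend it linearly, and put $K_e^\circ=K_e-w(K_e)$. For a word $\ell$ of length $|\ell|$ define
\begin{equation}\label{eq.loop}
\cL_bw(\ell)=-\tfrac12|\ell|\,w(\ell)+\mathcal Sw(\ell)+b\,\mathcal Dw(\ell),
\end{equation}
where the last two terms are as follows.
\begin{itemize}
\item $\mathcal Sw(\ell)$ is a sum over unordered pairs of letters that belong to the same link. If up to rotation $\ell=U_e^{\pm1}xU_e^{\pm1}y$ with equal signs, the pair contributes $-w(U_e^{\pm1}x)w(U_e^{\pm1}y)$. If $\ell=U_exU_e^{-1}y$, it contributes $w(x)w(y)$.
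\item $\mathcal Dw(\ell)$ is a sum over letters. Replace the letter $U_e$ by $\frac12K_e^\circ U_e$, or the letter $U_e^{-1}$ by $-\frac12U_e^{-1}K_e^\circ$, and apply $w$.
\end{itemize}
The equations $\cL_bw=0$ are those of Makeenko and Migdal \cite{MM}. Since $\mathcal Sw(\ell)$ involves only shorter words, they have a unique solution with values in $\BC[[b]]$, by induction on the order in $b$ and then on the length. We call it $W$ for the lattice and $W^{\mathrm{red}}$ for the reduced model. Note that the equation of a closed lattice path involves only closed paths.

\begin{lemma}\label{lem.lift}
Suppose that $w$ is defined on the words of the reduced model and vanishes on open paths. For closed $\ell$ put $\tilde w(\ell)=z(\ell)w(\bar\ell)$. Then $\cL_b\tilde w(\ell)=z(\ell)\,\cL_bw(\bar\ell)$.
\end{lemma}

\begin{proof}
Two letters of $\bar\ell$ with the same index split it into closed paths exactly when they come from the same edge of $\ell$. The other pairs contribute zero. The factor $z(\ell)$ is multiplicative under splitting, and inserting a plaquette changes it by the phase that appears in the corresponding reduced staple.
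\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.formal}]
The center symmetry preserves the equations, so by uniqueness it fixes $W^{\mathrm{red}}$. Hence $W^{\mathrm{red}}$ vanishes on open paths. Now apply Lemma \ref{lem.lift} and uniqueness on closed lattice paths.
\end{proof}

\subsection{The stationary equations}

A \emph{state} is a function $w(\ell)=\tau(U_\ell)$, where the $U_e$ are unitaries in a von Neumann algebra with a faithful normal tracial state $\tau$. We write $\|x\|$ for the operator norm and $\|x\|_2=\tau(x^*x)^{1/2}$. For a polynomial in the links, both norms are determined by $w$.

States form a compact metrizable space, and $\ell\mapsto\tr U_\ell$ is a random state (links outside the box are set equal to $1$). A \emph{limit state} is a random state obtained as a limit in law along a subsequence on which the twist converges.

\begin{lemma}\label{lem.limit}
A limit state almost surely satisfies $\cL_bw=0$.
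\end{lemma}

\begin{proof}
Let $T_i$ be a basis of $\mathfrak{su}(N)$ that is orthonormal for $\Tr x^*y$, and let $\partial_{e,i}$ be the derivative along $U_e\mapsto e^{tT_i}U_e$. Fix $\ell$, put $f=\tr U_\ell$, and let
$$L=\frac1{2N}\sum_{e,i}\big(\partial_{e,i}^2+(\partial_{e,i}S)\partial_{e,i}\big),$$
where $e$ runs over the links of $\ell$. We have $\partial_{e,i}S=-bN\Tr(T_iK_e)$, and
$$\sum_iT_ixT_i=-\Tr x+x/N,\qquad\sum_i\Tr(T_ix)T_i=\tr x-x .$$
Hence $Lf$ equals \eqref{eq.loop}, evaluated on the random state, up to $O(N^{-2})$. A fixed polynomial $g$ in normalized traces of words satisfies $\sum_i|\partial_{e,i}g|^2=O(1/N)$. Integration by parts therefore gives
$$\BE|Lf|^2=-\frac1{2N}\sum_{e,i}\BE\,\partial_{e,i}f\;\partial_{e,i}\overline{Lf}=O(N^{-2}).\qedhere$$
\end{proof}

\subsection{The evolution equations}

Start from unitaries $U_e(0)$ in a tracial von Neumann algebra $\cB_0$. Adjoin free Brownian motions $X_e$, free from each other and from $\cB_0$. Let $\cB_s$ be generated by $\cB_0$ and these motions up to time $s$. Define $Y=Y_e(t,s)$ by
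$$dY=i\,dX_e\,Y-\tfrac12Y\,dt,\qquad Y_e(s,s)=1 .$$
By \cite{Bi}, $Y$ is unitary and free from $\cB_s$. With $u=t-s$, it satisfies
\begin{equation}\label{eq.Y}
\tau(Y)=e^{-u/2},\qquad\tau(Y^2)=(1-u)e^{-u},\qquad\|Y-1\|=O(\sqrt u).
\end{equation}

Let $b(t)$ be a complex coupling that is constant between consecutive integers. Put
$$\xi_e=\tfrac12b(t)\big(K_e-\tau(K_e)\big),\qquad k_e=U_eU_e^*-1 .$$
For $j$ an integer and $j\le t\le j+1$, set $c_e=1+\frac14k_e(j)$ and $G_e(t)=c_eY_e(t,j)c_e^{-1}$, and solve
\begin{equation}\label{eq.run}
U_e(t)=G_e(t)\Big(U_e(j)+\int_j^tG_e(r)^{-1}\xi_e(r)U_e(r)\,dr\Big).
\end{equation}
This is an ordinary differential equation for $(G_e^{-1}U_e)_e$ in the Banach space of bounded families of operators. We call the solution a \emph{run}, and we stop it if $\sup_e\|k_e\|$ reaches $1/2$. Until then $\|U_e^{\pm1}\|\le2$, so the solution can be continued. If the coupling is real, the $\xi_e$ are anti-self-adjoint on unitary configurations. In that case the links stay unitary, $c_e=1$, and the run never stops.

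In differential form,
$$dU_e=i\,c_e\,dX_e\,c_e^{-1}U_e-\tfrac12U_e\,dt+\xi_eU_e\,dt .$$
Apply the free It\^o formula \cite{BS}, whose rule is $dX_e\,x\,dX_f=\delta_{ef}\tau(x)\,dt$ for adapted $x$. The factors $c_e$ cancel inside each trace. We find that $w_t(\ell)=\tau(U_\ell(t))$ satisfies
\begin{equation}\label{eq.flow}
\frac{d}{dt}w_t=\cL_{b(t)}w_t .
\end{equation}
The same holds for any other choice of $c_e\in\cB_j$ with $\|c_e^{\pm1}\|$ bounded.

\begin{lemma}\label{lem.unique}
Two solutions of \eqref{eq.flow} that have the same initial value and satisfy $|w_t(\ell)|\le R^{|\ell|}$ for some $R\ge1$ coincide. The same is true for the subsystem of closed lattice paths.
\end{lemma}

\begin{proof}
Let $\delta_n$ be the supremum of their difference on words of length $n$. For each $j$, at most $2n$ splittings of such a word have a factor of length $j$. Hence
$$\delta_n(t)\le Cn\int_0^t\Big(\sum_{j\le n}R^{n-j}\delta_j+\delta_{n+4}+R^n\delta_4\Big)dr ,$$
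where $C$ depends on $R$ and the coupling. For a suitable $C'$, induction on $i$ gives
$$\delta_n(t)\le2(2R)^n(C't)^i\frac{(n+4i)^i}{i!}\le2(2eR)^n(e^4C't)^i .$$
So $\delta_n(t)=0$ when $e^4C't<1$, and we can repeat the argument from a later time.
\end{proof}

In particular, if a state solves $\cL_bw=0$ with $b$ real, its run with coupling $b$ has $w_t=w$ for all $t$.

\section{Proof of Theorem \ref{thm.main}}\label{sec.proof}

We deduce Theorem \ref{thm.main} from the following bound, which is proved in Sections \ref{sec.dyn} and \ref{sec.Z}.

\begin{theorem}\label{thm.bound}
Let $B<1$ for the reduced model, or $B<2$ for the lattice model. There are integers $d_0$ and $t_0$ such that the following holds almost surely for every limit state $w$ with $d\ge d_0$ and real coupling $|b|\le B$. For every complex $|a|\le B$, the run from $w$ with coupling $b$ before time $t_0$ and coupling $a$ afterwards never stops. In particular its traces satisfy
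$$|w_t(\ell;a)|\le2^{|\ell|}\qquad(t\ge0).$$
If $B$ is smaller than an absolute constant, one can take $d_0=2$.
\end{theorem}

\subsection{Two lemmas on holomorphic functions}

The first is a form of Vitali's theorem; compare \cite[Lemma 3.1]{GL}.

\begin{lemma}\label{lem.vitali}
Let $f_t$ be uniformly bounded holomorphic functions on $|a|<B$. Suppose that each Taylor coefficient at $0$ converges as $t\to\infty$. Then the limiting series converges for $|a|<B$, and $f_t(a)$ tends to its sum.
\end{lemma}

\begin{proof}
By Cauchy's estimate the $n$th coefficient is $O(B^{-n})$, uniformly in $t$. Apply dominated convergence.
\end{proof}

\begin{lemma}\label{lem.coeff}
In the setting of Theorem \ref{thm.bound}, $w_t(\ell;a)$ is holomorphic in $|a|<B$. As $t\to\infty$, its Taylor coefficients converge to those of the formal solution.
\end{lemma}

\begin{proof}
The $c_e$ do not depend holomorphically on $a$, so we freeze them. Fix $a_0$ and $t$. For $a$ near $a_0$, solve \eqref{eq.run} with the operators $G_e$ of the run at $a_0$. The solution exists up to time $t$, is bounded, and is holomorphic in $a$. Its traces solve \eqref{eq.flow}, so by Lemma \ref{lem.unique} they equal $w_t(\ell;a)$.

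For $t\ge t_0$ and nonempty $\ell$, the coefficient $y$ of $a^n$ in $w_t(\ell;a)$ satisfies $\dot y=-\frac12|\ell|y+g$. Here $g$ is a polynomial in finitely many coefficients, each of which either has lower order, or has order $n$ and belongs to a shorter word. By induction $g$ converges, and then $y$ converges to $2g(\infty)/|\ell|$. This is the recursion that defines the formal solution.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

Enlarge $B$ slightly, so that $|b|<B$, and let $w$ be a limit state of either model. By Theorem \ref{thm.bound} and the two lemmas above, the formal solution converges for $|a|<B$, and $w_t(\ell;a)$ tends to its sum. By Lemmas \ref{lem.limit} and \ref{lem.unique}, $w_t(\ell;b)=w(\ell)$ for all $t$. So almost surely $w$ is the sum of the formal solution at $b$.

Theorem \ref{thm.formal} now identifies all subsequential limits in Theorem \ref{thm.main}. They are deterministic and do not depend on the subsequence, which gives convergence in probability. \qed

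\medskip
For the lattice model, this argument applies whenever $B<2$.

\section{Estimates of the free dynamics}\label{sec.dyn}

Throughout this section $|b(t)|\le2$. The notation $O(\cdot)$ refers to the operator norm, and its constants are absolute. Constants $C_T$ depend only on $T$.

\subsection{The mean field approximation}

Part (a) of the next lemma is a weak form of an inequality of Voiculescu \cite{Vo}, extended to amalgamated products by Junge \cite{Ju}.

\begin{lemma}\label{lem.free}
{\rm(a)} Let $x_1,\dots,x_n$ lie in algebras that are free over a subalgebra, and have conditional expectation zero. Then $\|\sum x_i\|\le2\sqrt n\max\|x_i\|$.

{\rm(b)} If $\tau(y)=0$ and $y$ is free from a von Neumann algebra containing $x$ and $x'$, then
$$\|xyx'\|\le\|y\|\big(\|x\|_2\|x'\|+\|x\|\|x'\|_2\big).$$
\end{lemma}

\begin{proof}
In $L^2$ of the free product, let $Q_i$ project onto the span of the alternating centered products that begin in the $i$th algebra. These projections are mutually orthogonal, and $x_i=Q_ix_i+(1-Q_i)x_iQ_i$. Each of the two resulting sums has norm at most $\sqrt n\max\|x_i\|$. For (b), decompose $y$ in the same way, with projection $Q$, and use $Qx^*xQ=\|x\|_2^2Q$ and $Qx'x'^*Q=\|x'\|_2^2Q$.
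\end{proof}

Fix an integer time $s$. Let $\cM_e$ be generated by $\cB_s$ and the increments of $X_e$ after $s$. These algebras are free over $\cB_s$. Let $E$ and $E_e$ be the conditional expectations onto $\cB_s$ and $\cM_e$. At times $t\ge s$ put
$$\bar U_e^\pm=E_e(U_e^{\pm1}),\qquad M_e^\pm=E(U_e^{\pm1}),\qquad M_e=M_e^+ .$$
Let $\bar\Sigma_e$ be obtained from $\Sigma_e$ by replacing each $U_f^{\pm1}$ by $\bar U_f^\pm$.

\begin{lemma}\label{lem.mf}
If a run exists on $[s,t]$ and $t-s\le T$, then at time $t$
$$\|\Sigma_e-E_e\bar\Sigma_e\|\le C_T\,d^{-1/2}.$$
The same holds for $\Sigma_e^\sharp$.
\end{lemma}

\begin{proof}
Let $\Delta(r)=\sup_{e,\pm}\operatorname{dist}(U_e(r)^{\pm1},\cM_e)$, so that $\Delta(s)=0$. Then $\|U_e^{\pm1}-\bar U_e^\pm\|\le2\Delta$, and $\Sigma_e-\bar\Sigma_e=O(\Delta)$.

Group the staples in $\bar\Sigma_e$ by their transverse direction. The $d-1$ groups lie in algebras generated by $\cM_e$ and the increments of disjoint sets of other Brownian motions. These algebras are free over $\cM_e$. By Lemma \ref{lem.free}(a),
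$$\Sigma_e-E_e\bar\Sigma_e=O(\Delta+d^{-1/2}),$$
and likewise for $\Sigma_e^\sharp$. Thus $\xi_e$ is within $O(\Delta+d^{-1/2})$ of $\cM_e$.

On $[j,j+1]$, the operators $c_e^{\pm1}$, and hence $G_e^{\pm1}$, are within $O(\Delta(j))$ of $\cM_e$. Now use \eqref{eq.run} and its counterpart
$$U_e(t)^{-1}=\Big(U_e(j)^{-1}-\int_j^tU_e^{-1}\xi_eG_e\,dr\Big)G_e(t)^{-1}.$$
They give $\Delta(r)\le C\Delta(j)+C\int_j^r(\Delta+d^{-1/2})$ on that interval, with $C$ absolute. Gronwall's inequality yields $\Delta(t)\le C_Td^{-1/2}$.
\end{proof}

Freeness makes $E_e\bar\Sigma_e$ explicit. On the lattice a staple consists of three distinct links other than $e$. So $E_e\bar\Sigma_e$ is an average of products of three operators $M_f^\pm$, and
\begin{equation}\label{eq.mflat}
E_e\bar\Sigma_e\in\cB_s,\qquad\|E_e\bar\Sigma_e\|\le\sup_{f,\pm}\|M_f^\pm\|^3 .
\end{equation}
In the reduced model we use instead the identity
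\begin{equation}\label{eq.mfred}
E_\mu(yxy')=E(y)\,(x-Ex)\,E(y')+E\big(y\,(Ex)\,y'\big),
\end{equation}
valid for $x\in\cM_\mu$ and $y,y'\in\cM_\nu$ with $\nu\ne\mu$.

\subsection{Distance from the unitary group}

\begin{lemma}\label{lem.cool}
Suppose that $\sup_e\|\xi_e\|\le\e$ on $[0,t]$, where $\e$ is smaller than an absolute constant. Then $k_e=O(\e)$ on $[0,t]$.
\end{lemma}

\begin{proof}
We drop the index $e$. By continuity it suffices to argue under the extra assumption $\|k\|\le\sqrt\e$. For $j\le r\le j+1$ we have $U(r)=G(r)U(j)+O(\e)$. Expanding to first order in $k(j)$ gives
\begin{equation}\label{eq.k}
k(r)=\tfrac12\big(k(j)+Y(r,j)k(j)Y(r,j)^*\big)+O(\e).
\end{equation}

The Fuglede--Kadison determinant $\det V=\exp\tau(\log|V|)$ is multiplicative on invertible operators, and $\frac d{dt}\log\det V=\Re\tau(\dot VV^{-1})$; see \cite{FK}. Since $\det G=1$ and $\tau(\xi)=0$, we get $\det U=1$. Thus $\tau\log(1+k)=0$, and so $\tau(k)=O(\e)$.

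Write $Y=Y(j+1,j)$ and $A_jx=\frac12(x+YxY^*)$. Let $x\in\cB_j$ be self-adjoint with $\tau(x)=0$ and $\|x\|\le1$. Then $\|A_jx\|\le1$, and by freeness
$$\|A_jx\|_2^2=\tfrac12(1+e^{-1})\|x\|_2^2 .$$
Let $p$ be the spectral projection of $|x|$ for $(\frac1{20},1]$. Then $\pm x\le p+\frac1{20}$ and $\|p\|_2\le20\|x\|_2$. By Lemma \ref{lem.free}(b),
$$\|p+YpY^*\|\le1+\|pYp\|\le1+e^{-1/2}+4\|p\|_2 .$$
Hence $\|A_jx\|\le0.86+40\|x\|_2$. It follows that $\|A_{j+n-1}\cdots A_jx\|\le0.9$ for an absolute constant $n$.

Apply this to the centered part of $k(j)$. With \eqref{eq.k} we obtain $\|k(j+n)\|\le0.9\|k(j)\|+O(\e)$. Since $k(0)=0$, the lemma follows.
\end{proof}

Every run with $|b(t)|\le B$ has $\xi_e=O(B)$. So if $B$ is smaller than an absolute constant, no run stops. This proves Theorem \ref{thm.bound} for such $B$, in every dimension.

\subsection{Stability at complex coupling}

Call a state \emph{$\e$-disordered} if $\|\Sigma_e\|\le\e$ for all $e$ and, in the reduced model, also $|\tau(U_\mu)|\le\e$ for all $\mu$.

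\begin{proposition}\label{prop.stable}
Let $B$ be as in Theorem \ref{thm.bound}. There are $\e>0$, $t_0$ and $d_0$ such that, for $d\ge d_0$ and real $|b|\le B$, the conclusion of that theorem holds for every $\e/4$-disordered state with $\cL_bw=0$.
\end{proposition}

\begin{proof}
Let $\e$ be small, and put $t_0=T=\lceil2\log(1/\e)\rceil$ and $\theta=\e T$. Then $\theta^2=o(\e)$ as $\e\to0$. Take $d$ so large that $C_{T+1}d^{-1/2}\le\theta^2$. Let
$$\sigma(t)=\sup_e\max\big(\|\Sigma_e(t)\|,\|\Sigma_e^\sharp(t)\|\big).$$
By stationarity $\sigma\le\e/4$ on $[0,t_0]$. We show that if $\sigma\le\e$ on $[0,t_1]$, then $\sigma\le\e/2$ there. Continuity and Lemma \ref{lem.cool} then imply that the run never stops.

Let $t_0\le t\le t_1$, and take $s=\lfloor t\rfloor-T$. We have $\xi_e=O(\e)$. By Lemma \ref{lem.cool}, $G_e(r)=Y_e(r,j)+O(\e)$ on each unit interval. Therefore
\begin{equation}\label{eq.nearfree}
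U_e(t)^{\pm1}=\big(Y_e(t,s)U_e(s)\big)^{\pm1}+O(\theta).
\end{equation}
The same approximation holds for $\bar U_e^\pm$, and \eqref{eq.Y} gives $M_e^\pm=O(\theta)$. On the lattice, Lemma \ref{lem.mf} and \eqref{eq.mflat} now give $\sigma(t)=O(\theta^2)$, as required.

For the reduced model, apply \eqref{eq.mfred} to each staple. The first term is $O(\theta^2)$. In the second term, use \eqref{eq.nearfree} and the identity
$$E(YxY^*)=E(Y^*xY)=\tau(x)+e^{-(t-s)}\big(x-\tau(x)\big)\qquad(x\in\cB_s).$$
With $\zeta=\frac1{d-1}\sum_{\nu\ne\mu}\Re z_{\mu\nu}\in[-1,1]$, the result is
\begin{equation}\label{eq.scalar}
\Sigma_\mu=\zeta\,\tau(U_\mu)+O(\theta^2),\qquad\Sigma_\mu^\sharp=\zeta\,\tau(U_\mu^{-1})+O(\theta^2).
\end{equation}

It remains to bound $y=\tau(U_\mu)$. By \eqref{eq.flow},
$$\dot y=-\tfrac12y+\tfrac a2\big(\zeta y-\tau(\Sigma_\mu^\sharp U_\mu^2)\big).$$
For $x$ free from $Y$ we have $\tau(YxYx)=\tau(Y)^2\tau(x^2)+(\tau(Y^2)-\tau(Y)^2)\tau(x)^2$. So \eqref{eq.Y} and \eqref{eq.nearfree} give $\tau(U_\mu^2)=O(\theta)$. Also $\tau(U_\mu^{-1})=O(\theta)$. By \eqref{eq.scalar},
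$$\dot y=-\tfrac12(1-a\zeta)\,y+O(\theta^2)\qquad\text{on }[t_0,t_1].$$
Since $|a\zeta|\le B<1$, we get $|y|\le\e/4+O(\theta^2)/(1-B)$. The same argument bounds $\tau(U_\mu^{-1})$. For small $\e$, \eqref{eq.scalar} now gives $\sigma(t)\le\e/2$.
\end{proof}

To finish the proof of Theorem \ref{thm.bound}, we must show that limit states are disordered.

\subsection{Disorder in the lattice model}

\begin{proposition}\label{prop.lat}
Given $B<2$ and $\e>0$, there are $T$ and $d_0$ with the following property. For $d\ge d_0$, every lattice run with constant real coupling $|b|\le B$ has $\sup_e\|\Sigma_e(T)\|\le\e$. In particular, every state with $\cL_bw=0$ is $\e$-disordered.
\end{proposition}

\begin{proof}
Take $s=0$ and put $m=\sup_e\|M_e\|\le1$. Fix a link and drop its index. Write $A=E_e\bar\Sigma_e$ and $V=U-M$. By \eqref{eq.mflat}, $A\in\cB_0$ and $\|A\|\le m^3$. We have $\dot M=-\frac12M+E(\xi U)$. On $[0,T]$, up to an error of norm $\eta=C_Td^{-1/2}$, Lemma \ref{lem.mf} turns this into
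$$\dot M=-\tfrac12M-\tfrac b2\tau(K)M+\tfrac b2\big(A-MA^*M-E(VA^*V)\big).$$

Put $y=\|M\|$. At a time where $y$ is differentiable, choose unit vectors $u_n,v_n\in L^2(\cB_0)$ with $\la u_n,Mv_n\ra\to y$. Left difference quotients give $\dot y\le\liminf\Re\la u_n,\dot Mv_n\ra$. Moreover $Mv_n-yu_n\to0$ and $M^*u_n-yv_n\to0$. Since $U$ is unitary, $\|Vv_n\|^2$ and $\|V^*u_n\|^2$ tend to $1-y^2$.

In the limit, the term with $\tau(K)$ is purely imaginary. Each of $A-MA^*M$ and $E(VA^*V)$ has a matrix element whose real part is at most $(1-y^2)\|A\|$ in absolute value. Thus
$$\dot y\le-\tfrac12y+Bm^3(1-y^2)+\eta .$$
The functions $\|M_e\|$ are uniformly Lipschitz. Integrate this inequality over $[t-h,t]$ for a link with $\|M_e(t)\|\ge m(t)-h^2$, and let $h\to0$. Almost everywhere,
$$\dot m\le-\tfrac12m+Bm^3(1-m^2)+\eta\le-\big(\tfrac12-\tfrac B4\big)m+\eta .$$
Take $T$ large and then $d$ large. Then $m(T)$ is small, and so is $\|\Sigma_e(T)\|$ by Lemma \ref{lem.mf}.
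\end{proof}

\subsection{Disorder in the reduced model}

Here the dynamics serves to pass from $L^2$ to the operator norm. The $L^2$ bound itself is proved in the next section.

\begin{proposition}\label{prop.red}
Given $\e>0$, there are $\e_1>0$ and $d_0$ with the following property. Let $d\ge d_0$, let $b\in[-1,1]$, and let $w$ be a state of the reduced model with $\cL_bw=0$. If $\max_\mu\|\Sigma_\mu\|_2\le\e_1$, then $w$ is $\e$-disordered.
\end{proposition}

\begin{proof}
Let $h\le1/8$ be small and put $\e_1=h^3/4$. Consider the stationary run from $w$, with $s=0$. Since $\|\xi_\mu\|_2\le\e_1$, the equation $\dot M_\mu=-\frac12M_\mu+E(\xi_\mu U_\mu)$ gives
\begin{equation}\label{eq.M2}
\|M_\mu(t)\|_2\le e^{-t/2}+2\e_1\le h^3\qquad\text{for }t\ge T_1:=2\log(2/h^3).
\end{equation}
In particular $|\tau(U_\mu)|\le h^3$. Choose $n$ with $(1-h/10)^n\le h$, put $T=T_1+nh$, and take $d$ so large that $C_Td^{-1/2}\le h$. Define
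$$\rho(t)=\sup\big\{\|pU_\mu(t)p\|\;:\;1\le\mu\le d,\ p\in\cB_0\text{ a projection},\ \tau(p)\le h^2\big\}.$$

\emph{Step 1. For $T_1\le t\le T$ we have $\|\Sigma_\mu\|\le\rho^3+O(h)$.}

By Lemma \ref{lem.mf} it suffices to bound $E_\mu(VxV^*)$, where $x=\bar U_\mu^+$ and $V=\bar U_\nu^\pm$. Let $p\in\cB_0$ be the join of the spectral projections for $(h,\infty)$ of $|M_\mu|$, $|M_\mu^*|$, $|M_\nu|$ and $|M_\nu^*|$. By \eqref{eq.M2}, $\tau(p)\le4h^4$.

The remainder $x'=x-pxp$ satisfies $px'p=0$ and $Ex'=O(h)$. Also $EV=(EV)p+O(h)$. So \eqref{eq.mfred} gives $E_\mu(Vx'V^*)=O(h)$. For the main term, the Cauchy--Schwarz inequality for $E_\mu$ gives
$$\|E_\mu(VpxpV^*)\|\le\|pxp\|\,\|g\|\le\rho\|g\|,\qquad g=E(VpV^*).$$
Let $q\in\cB_0$ be the spectral projection of $g$ for $(h,\infty)$. Since $\tau(g)\le\tau(p)$, we have $\tau(p\vee q)\le8h^3\le h^2$. Therefore $\|qgq\|\le\|qVp\|^2\le\rho^2$, and $\|g\|\le\rho^2+h$. This proves Step 1.

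\emph{Step 2. For $T_1\le t\le T-h$ we have $\rho(t+h)\le(1-h/10)\rho(t)+O(h^{3/2})$.}

Fix $\mu$ and a projection $p$ as in the definition of $\rho$. By \eqref{eq.Y} and \eqref{eq.run},
$$U_\mu(t+h)=Ye^{h\xi}U+O(h^{3/2}),$$
where $Y=Y_\mu(t+h,t)$, $\xi=\xi_\mu(t)$ and $U=U_\mu(t)$. We have $Y-e^{-h/2}=O(\sqrt h)$ and $\|p\|_2\le h$. So Lemma \ref{lem.free}(b) gives
$$pU_\mu(t+h)p=e^{-h/2}\,pe^{h\xi}Up+O(h^{3/2}).$$
For a unit vector $v$, the number $\arcsin\|pv\|$ is its spherical distance from $\ker p$. The flow $e^{r\xi}$ moves unit vectors with speed at most $\|\xi\|$. By concavity of $\theta\mapsto\sin\min(\theta,\pi/2)$,
$$\|pe^{h\xi}Up\|\le\rho+h\|\xi\|\sqrt{1-\rho^2}.$$
Finally $\|\xi\|\le\|\Sigma_\mu\|\le\rho^3+O(h)$, and $\rho^2\sqrt{1-\rho^2}\le2/5$. This proves Step 2.

After $n$ steps, $\rho(T)=O(\sqrt h)$. By Step 1 and stationarity, $\Sigma_\mu=O(h)$ in the state $w$.
\end{proof}

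\section{Estimates of the partition function}\label{sec.Z}

This section concerns the reduced model at finite $N$. The action and the norms $\|\Sigma_\mu\|_2$ do not change when the links are multiplied by phases, so we may take the group to be $U(N)$.

Let $\cH$ be the space of $N\times N$ matrices with inner product $\la x,y\ra=\tr x^*y$ and norm $\|\cdot\|_2$. It has dimension $N^2$, and unitary matrices are unit vectors. We write $\Ad_Vx=VxV^*$.

\subsection{A Gaussian bound}

\begin{lemma}\label{lem.gauss}
Let $\mathbf U\in\cH^j$ consist of independent Haar unitaries, and let $0\le\Lambda<1$ be an operator on $\cH^j$. Then
$$\BE\exp\big(N^2\la\mathbf U,\Lambda\mathbf U\ra\big)\le\det(1-\Lambda)^{-1}.$$
\end{lemma}

\begin{proof}
Fix a matrix $A$, and let $x$ be the list of eigenvalues of $A^*A$. For a partition $\lambda$, let $f^\lambda$ be the number of standard tableaux. Let $\tilde s_\lambda=s_\lambda(x)/s_\lambda(1^N)$ be the normalized Schur polynomial, set equal to $0$ if $\lambda$ has more than $N$ rows. Schur--Weyl duality and orthogonality give
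$$m_k:=\BE|\Tr A^*U|^{2k}=\sum_{|\lambda|=k}(f^\lambda)^2\tilde s_\lambda .$$

For a box $\square$ that can be added to $\lambda$, let $c_\square$ be its content, and put $p_\square=f^{\lambda+\square}/((k+1)f^\lambda)$. Pieri's rule and the hook-content formula give
$$\sum_\square p_\square(N+c_\square)\,\tilde s_{\lambda+\square}=N\|A\|_2^2\,\tilde s_\lambda .$$
Taking $A=1$ and all large $N$ shows that $\sum p_\square=1$ and $\sum p_\square c_\square=0$. Sra proved that, for $x\ge0$, the normalized Schur polynomials increase in the dominance order \cite{Sr}. Hence $\tilde s_{\lambda+\square}$ increases with $c_\square$. By Chebyshev's sum inequality, $\sum p_\square c_\square\tilde s_{\lambda+\square}\ge0$. Therefore
$$\sum_\square p_\square\tilde s_{\lambda+\square}\le\|A\|_2^2\,\tilde s_\lambda .$$
Multiply by $(k+1)(f^\lambda)^2$ and sum over $\lambda$. The branching rule gives $m_{k+1}\le(k+1)\|A\|_2^2m_k$. Thus
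$$\BE e^{2N\Re\la A,U\ra}=\sum_k\frac{m_k}{k!^2}\le e^{\|A\|_2^2}.$$
If $g$ is a standard complex Gaussian vector in $\cH^j$, we conclude that
$$\BE e^{N^2\la\mathbf U,\Lambda\mathbf U\ra}=\BE e^{2N\Re\la\Lambda^{1/2}g,\mathbf U\ra}\le\BE e^{\la g,\Lambda g\ra}=\det(1-\Lambda)^{-1}.\qedhere$$
\end{proof}

Let $\gamma_{j,r}$ be the maximum of $\sum_{\nu\le j}\|QU_\nu\|_2^2$ over projections $Q$ of $\cH$ of rank at most $r$. It is the sum of the $r$ largest eigenvalues of the Gram matrix of $U_1,\dots,U_j$. So it is also the maximum of $\la\mathbf U,(\Pi\otimes1)\mathbf U\ra$ over projections $\Pi$ of $\BC^j$ of rank at most $r$. These projections have arbitrarily fine nets whose size does not depend on $N$. Under Haar measure, Lemma \ref{lem.gauss} therefore gives, for $0<B<1$,
\begin{equation}\label{eq.gram}
N^{-2}\log\BE e^{BN^2\gamma_{j,r}}\le rL+o(1),\qquad L=\log\frac1{1-B},
\end{equation}
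as $N\to\infty$.

\subsection{The entropy inequality}

Let $Z_b$ be the integral of $e^S$ against Haar measure.

\begin{proposition}\label{prop.Z}
Given $0<B<1$ and $\eta>0$, there is $d_0$ such that, for $d\ge d_0$, real $|b|\le B$ and all twists,
$$\limsup_{N\to\infty}N^{-2}\log Z_b\le\eta d .$$
\end{proposition}

\begin{proof}
Expectations now refer to the reduced model. Let $N^2h_\mu$ be the mean relative entropy, with respect to Haar measure, of the law of $U_\mu$ given $U_1,\dots,U_{\mu-1}$. By the chain rule,
\begin{equation}\label{eq.var}
N^{-2}\log Z_b=N^{-2}\BE S-\sum_\mu h_\mu .
\end{equation}
We will twice use the inequality $\BE_\pi f\le H(\pi|\pi_0)+\log\BE_{\pi_0}e^f$.

Fix large integers $\kappa$ and $r$. Condition on $U_1,\dots,U_{\mu-1}$, and let $\Gamma$ be the conditional mean of the rank one operator $|U_\mu\ra\la U_\mu|$ on $\cH$. It is positive and has trace one. For $\nu<\mu$, the conditional mean of the normalized trace of the $(\nu,\mu)$ plaquette is $q_{\mu\nu}=\Tr(\Gamma\Ad_{U_\nu})$. Let $P$ be the spectral projection of $\Gamma$ for $(\kappa/N^2,\infty)$. We estimate the contributions of $\Gamma P$ and $\Gamma(1-P)$ separately.

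\emph{The large eigenvalues.} Their contribution to $|q_{\mu\nu}|$ is at most $\Tr\Gamma P$. The rank of $P$ is at most $N^2/\kappa$. Apply the entropy inequality to the conditional law of $U_\mu$, and Lemma \ref{lem.gauss} with $\Lambda=BP$. This gives
\begin{equation}\label{eq.spike}
B\,\BE\Tr\Gamma P\le h_\mu+L/\kappa .
\end{equation}

\emph{The small eigenvalues.} Write $\Gamma(1-P)=\sum_i|R_i\ra\la R_i|$, with orthogonal matrices $R_i\in\cH$ such that $\|R_i\|_2^2\le\kappa/N^2$. By cyclicity of the trace, the contribution to $q_{\mu\nu}$ is
$$\sum_i\tr(R_i^*U_\nu R_iU_\nu^*)=\la U_\nu,\Psi U_\nu\ra,\qquad\Psi x=\sum_iR_i^*xR_i .$$
Since $\Gamma(1-P)\le\Gamma$ and $U_\mu$ is unitary, we have $\sum R_i^*R_i\le1$ and $\sum R_iR_i^*\le1$. By Cauchy--Schwarz, $\Psi$ is a contraction of $\cH$. Its Hilbert--Schmidt norm satisfies
$$\|\Psi\|_{\mathrm{HS}}^2=\sum_{i,j}|\Tr R_i^*R_j|^2=N^2\sum_i\|R_i\|_2^4\le\kappa .$$
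So all its singular values after the $r$th are at most $\sqrt{\kappa/r}$. Let $Q$ and $Q'$ project onto the first $r$ left and right singular vectors. Then
$$|\la U_\nu,\Psi U_\nu\ra|\le\tfrac12\big(\|QU_\nu\|_2^2+\|Q'U_\nu\|_2^2\big)+\sqrt{\kappa/r}.$$
Summed over $\nu<\mu$, the first term is at most $\gamma_{\mu-1,r}$. Apply the entropy inequality to the joint law of $U_1,\dots,U_{\mu-1}$, and use \eqref{eq.gram}:
\begin{equation}\label{eq.bulk}
B\,\BE\gamma_{\mu-1,r}\le\sum_{\nu<\mu}h_\nu+rL+o(1).
\end{equation}

Now sum over all pairs $\nu<\mu$. Each $h_\mu$ occurs $\mu-1$ times through \eqref{eq.spike} and $d-\mu$ times through \eqref{eq.bulk}, hence exactly $d-1$ times. Therefore
$$N^{-2}\BE S\le\frac B{d-1}\sum_{\nu<\mu}\BE|q_{\mu\nu}|\le\sum_\mu h_\mu+d\big(L/\kappa+\sqrt{\kappa/r}\big)+2rL+o(1).$$
The entropies cancel in \eqref{eq.var}. Take $\kappa$ large, then $r$, and then $d$.
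\end{proof}

\subsection{Proof of Theorem \ref{thm.bound}}

For the lattice model, the theorem follows from Lemma \ref{lem.limit} and Propositions \ref{prop.stable} and \ref{prop.lat}. For the reduced model we use Proposition \ref{prop.red} in place of Proposition \ref{prop.lat}. It remains to show that, given $0<B<1$ and $\e_1>0$,
\begin{equation}\label{eq.goal}
\BP\big(\|\Sigma_\mu\|_2>\e_1\big)\to0\qquad(N\to\infty)
\end{equation}
for every $\mu$, once $d$ is large in terms of $B$ and $\e_1$.

Let $\eta>0$, and consider the event $F=\{\gamma_{d,1}>\eta d\}$. By \eqref{eq.gram}, its Haar probability satisfies $\BP_0(F)\le\exp(-N^2(B\eta d-L-o(1)))$. Choose $p>1$ with $pB<1$. H\"older's inequality gives
$$\BP(F)\le Z_b^{-1}Z_{pb}^{1/p}\,\BP_0(F)^{1-1/p}.$$
By Jensen's inequality, $\log Z_b$ is at least the Haar mean of $S$, which is bounded in $N$. Apply Proposition \ref{prop.Z} to $Z_{pb}$, with a tolerance much smaller than $\eta$. We find that $\BP(F)\to0$ when $d$ is large.

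Next write $\Sigma_\mu=\Phi U_\mu$, where
$$\Phi=\frac1{2(d-1)}\sum_{\nu\ne\mu}\big(z_{\nu\mu}\Ad_{U_\nu}+z_{\mu\nu}\Ad_{U_\nu}^{-1}\big).$$
This is a self-adjoint contraction of $\cH$ that does not depend on $U_\mu$. Outside $F$,
$$\|\Phi\|_{\mathrm{HS}}^2\le\frac{N^2}{(d-1)^2}\sum_{\nu,\nu'\ne\mu}|\la U_\nu,U_{\nu'}\ra|^2\le\frac{N^2\gamma_{d,1}}{d-1}\le2\eta N^2 .$$
Hence $\Tr|\Phi|\le N^2\sqrt{2\eta}$ with probability tending to one.

Condition on the other links, and assume this last bound. The density of $U_\mu$ is proportional to $\exp(bN^2\la U,\Phi U\ra)$. By Jensen's inequality, its normalizing constant is at least $e^{b\Tr\Phi}\ge e^{-\Tr|\Phi|}$. Put $\theta=(1-B)/2$, so that $b\Phi+\theta\Phi^2\le(1-\theta)|\Phi|$. By Lemma \ref{lem.gauss}, the conditional mean of $\exp(\theta N^2\|\Sigma_\mu\|_2^2)$ is at most
$$e^{\Tr|\Phi|}\det\big(1-(1-\theta)|\Phi|\big)^{-1}\le\exp\big((1+\theta^{-1})N^2\sqrt{2\eta}\big).$$
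If $\eta$ is so small that $(1+\theta^{-1})\sqrt{2\eta}<\theta\e_1^2$, Markov's inequality gives \eqref{eq.goal}. \qed

\section{Proof of Theorem \ref{thm.fail}}

Fix $1<b<2$ and $z=1$, and choose $0<\e<7(b-1)^2/(16b^2)$.

We begin with the lattice. For large $d$, Section \ref{sec.proof} shows that its Wilson loops converge to $W_\ell(b)$. This limit does not depend on the boxes, so it is invariant under the symmetries of $\BZ^d$. Hence $W_p(b)=\tau(\Sigma_eU_e^{-1})$. Proposition \ref{prop.lat} gives $|W_p(b)|\le\e$.

For the reduced plaquette we may again use the group $U(N)$. The formula of Gross and Witten \cite{GW}, proved in \cite{Jo}, states that
$$\lim_{N\to\infty}N^{-2}\log\int e^{2mN\Re\Tr U}\,dU=m^2\qquad(0\le m\le\tfrac12).$$
Take $m^2=(b-1)/(4b)<1/8$, and let $\pi$ be the probability measure with density proportional to this integrand. By convexity we may differentiate the limit in $m$. It follows that $\BE_\pi\Re\tr U\to m$, and that the relative entropy of $\pi$ is $(m^2+o(1))N^2$.

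Let $U$ and $V$ be independent with law $\pi$, and put $\alpha=\BE_\pi|\tr U|^2\ge m^2-o(1)$. By conjugation invariance, $\BE\Ad_V$ acts on traceless matrices as the scalar $(N^2\alpha-1)/(N^2-1)$. Hence
$$\BE\tr(VUV^{-1}U^{-1})=2\alpha-\alpha^2+o(1)\ge2m^2-m^4-o(1).$$
Use $\pi^{\otimes d}$ as a trial measure in the entropy inequality. This gives
$$\liminf_{N\to\infty}\frac{\log Z_b}{dN^2}\ge\frac b2(2m^2-m^4)-m^2=\frac{7(b-1)^2}{32b}.$$
On the other hand, \eqref{eq.var} and permutation symmetry give $\log Z_b\le\BE S=\frac12bdN^2\,\BE\Re\tr U_{\bar p}$. This proves the inequality in the theorem.

Finally, suppose that all open paths tend to zero along a subsequence. Take a limit state $w$ along a further subsequence. Almost surely it vanishes on open paths and satisfies $\cL_bw=0$. Start a lattice run with coupling $b$ by placing $U_\mu$ on every edge of direction $\mu$. By Lemmas \ref{lem.lift} and \ref{lem.unique}, the traces of closed paths are constant along this run. Proposition \ref{prop.lat} then gives $|w(\Sigma_\mu U_\mu^{-1})|\le\e$ for every $\mu$. Averaging over $\mu$ and over $w$, the mean reduced plaquette is at most $\e$ in the limit. This contradicts the inequality just proved. \qed

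\end{document}
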